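\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,enumerate}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dC}{\mathbb{C}}
\newcommand{\dD}{\mathbb{D}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\weak}{\rightsquigarrow}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}

\title[Random matrices with independent rows]
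{Spectrum of large random matrices with independent rows: the circular law without smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $n\times n$ random matrices with independent rows and dependent
entries. Under a weak moment bound, we prove that the limiting singular values
of the shifts determine the limiting eigenvalue distribution, as soon as each
row is unlikely to lie close to any given affine subspace of codimension at
least $n/(\log n)^3$. No density, symmetry or product structure is required.
It follows that the circular law holds whenever quadratic forms in the rows
concentrate at a polylogarithmic rate. This covers $4$-wise independent entries
and matrices built from linear codes. We also remove the density assumption from
the limit theorems for random Markov matrices, with finite variance and with
heavy tails. The proof uses no Littlewood--Offord theory. At a typical point of
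the plane, a very small singular value produces a long approximate Jordan chain,
and such a chain confines many rows to subspaces of large codimension.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

A basic model of a random matrix with dependent entries is obtained by sampling
independent random vectors $X_1,\dots,X_n$ in $\dC^n$ and using them as the rows
of a matrix $X$. The laws of the rows may depend on $n$ and on the index of the
row. We write $\la_1,\dots,\la_n$ for the eigenvalues of $X$, and
$s_1(A)\geq\dots\geq s_n(A)$ for the singular values of a matrix $A$. For
$z\in\dC$ we set
\[
\mu_X:=\frac1n\sum_{j=1}^n\delta_{\la_j},\qquad
\nu_{X,z}:=\frac1n\sum_{j=1}^n\delta_{s_j(X-z)}.
\]
Weak convergence is denoted by $\weak$, and $\cU$ is the uniform law on the unit
disc $\dD=\{|w|<1\}$.

The singular values of this model are well understood. The Marchenko--Pastur law
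holds when quadratic forms in the rows concentrate \cite{BaiZhou,PajorPastur},
and a condition of this type is also necessary \cite{Yaskov}. The shifted
matrices are treated in \cite{Adamczak}. Girko asserted that the circular law
$\mu_X\weak\cU$ also extends to independent rows under natural hypotheses; see
the discussion in \cite{BC}. The obstacle is the smallest singular value of
$X-z$, and the proofs known to us handle it through additional structure.

One such structure is independence of the entries, which gives access to
Littlewood--Offord theory and related combinatorial estimates. It underlies the
circular law of Tao and Vu \cite{TaoVu} and its sparse versions \cite{RT,SSS}.
Nguyen and Vu \cite{NguyenVu} adapted these estimates to sign matrices with a
given row sum. The other structure is smoothness. It is used for log-concave rows
by Adamczak \cite{Adamczak}, and for random Markov matrices by Bordenave, Caputo
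and Chafa\"\i\ \cite{BCC} and by Bordenave, Caputo, Chafa\"\i\ and Piras
\cite{BCCP}. Both papers on Markov matrices assume a bounded density, and in
\cite{BCC} this assumption is described as technical. Among recent works, Heiny
and Louvaris \cite{HL} study self-normalized heavy-tailed matrices. Han and Song
\cite{HanSong} avoid the smallest singular value by a second moment method, for
independent entries whose law satisfies a Dini condition, which excludes atoms.

In this paper we dispense with both structures. Our starting point is the
strategy of \cite{BCCP}, which goes back to \cite{TaoVu}. There, the singular
values of $X-z$ are identified first, and the moderately small ones are
controlled by the distance from a single row to a subspace of large codimension
\cite[Lem.~4.3]{BCCP}. That estimate tolerates strong dependence inside a row.
We show that, for almost every $z$, it also controls the smallest singular
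values. Our assumptions are the following.

\begin{enumerate}
\item[(H1)] For some $p\in(0,2]$, the sequence $\frac1n\sum_i\|X_i\|^p$ is bounded
in probability.
\item[(H2)] There is $B\geq1$ such that for all large $n$, all $i$, all
$a\in[(\log n)^{-3},1]$ and all affine subspaces $W\subset\dC^n$ with
$\codim W\geq an$,
\[
\dP\big(\dist(X_i,W)\leq a^B\big)\leq Ba^2 .
\]
\end{enumerate}
For almost sure statements, all matrices are defined on one probability space
and we add the following assumption.
\begin{enumerate}
\item[(H3)] The sequence in (H1) is almost surely bounded. Moreover there is
$b\geq1$ such that $\dP(\dist(X_i,W)\leq n^{-b})\leq n^{-2}$ for all large $n$,
all $i$ and all affine subspaces $W$ with $\codim W\geq n(\log n)^{-3}$.
\end{enumerate}
Note that (H2) does not involve hyperplanes, and that it is unchanged if a
deterministic matrix is added to $X$.

\begin{theorem}[Eigenvalues]\label{th:main}
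Assume (H1) and (H2). Suppose that for almost every $z\in\dC$ there is a
deterministic probability measure $\nu_z$ such that $\nu_{X,z}\weak\nu_z$ in
probability. Then there is a probability measure $\mu$ on $\dC$ such that
$\mu_X\weak\mu$ in probability, and for almost every $z$,
\begin{equation}\label{eq:pot}
\int_\dC\log|z-w|\,\mu(\dd w)=\int_0^\infty\log(s)\,\nu_z(\dd s).
\end{equation}
If (H3) also holds, then $\mu_X\weak\mu$ almost surely.
\end{theorem}

The proof rests on a deterministic observation. Let $z_0$ be a typical point, and
suppose that $X-z_0$ has $K$ singular values below $n^{-Ck}$. These small singular
values then persist on a disc around $z_0$, and the corresponding vectors can be
chosen holomorphic in $z$. Their Taylor coefficients form $K$ approximate Jordan
chains of length $k$, both on the left and on the right. The left chains are
supported on at least $kK$ rows. The right chains force each of these rows into a
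subspace of codimension $kK$ that is determined by the other rows. Thus even one
singular value, if small enough, imposes a constraint of large codimension.

The averaging over rows in this argument is modeled on the ``invertibility via
distance'' method of Rudelson and Vershynin \cite{RV}. Our notion of a typical
point is in the spirit of Cartan's lemma, and the holomorphic vectors come from
the usual Schur complement, or Grushin, reduction \cite{SZ}.

We turn to the circular law. The concentration of quadratic forms is measured by
\begin{equation}\label{eq:delta}
\delta_n:=\max_i\,\sup_\Pi\ \dE\,\Big|\,\|X_i\Pi\|^2-\frac{\rank\Pi}{n}\Big|,
\end{equation}
where $\Pi$ ranges over the orthogonal projections of $\dC^n$. Let $G$ be an
$n\times n$ matrix of i.i.d.\ centered complex Gaussian entries with variance
$1/n$.

\begin{theorem}[Circular law and universality]\label{th:circ}
If $\delta_n=O((\log n)^{-9})$, then $\mu_X\weak\cU$ in probability. More
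generally, if $N$ is deterministic with $\tr(NN^*)=O(n)$, then for every
continuous $f$ with compact support,
\[
\int f\,\dd\mu_{N+X}-\int f\,\dd\mu_{N+G}\longrightarrow0
\quad\text{in probability.}
\]
The same conclusions hold if $\delta_n\to0$ and (H2) is satisfied.
\end{theorem}

The condition $\delta_n\to0$ is the classical one for the Marchenko--Pastur law.
Up to a polylogarithmic rate, it therefore suffices for the circular law as well.
To our knowledge the conclusion is new in each of the following examples.

\begin{example}[Limited independence, codes and tensors]
{\em Suppose that the coordinates of $\sqrt n\,X_i$ are centered, have unit
variance and uniformly bounded fourth moments, and that any four of them are
independent. Then $\|X_i\Pi\|^2$ has the same mean and variance as for fully
independent coordinates, so $\delta_n=O(n^{-1/2})$.

In particular, $\sqrt n\,X_i$ may be a uniform word, written with signs $\pm1$,
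of a binary linear code of dual distance at least $5$. The Marchenko--Pastur law
for such matrices is due to Xia and Xiong \cite{XiaXiong}. For $n=2^r-1$ there is
such a code with $(n+1)^2$ words, namely the dual of a BCH code \cite{ABI}. So the
circular law holds for a sign matrix built from $O(n\log n)$ random bits. This
matrix has two equal rows with probability bounded away from zero.

One may also take $n=d^2$ and $\sqrt n\,X_i=u\otimes v$, with $u,v$ independent
and uniform in $\{\pm1\}^d$. Conditioning on $v$ shows that the variance of
$\|X_i\Pi\|^2$ is at most $4/d$, so $\delta_n\leq2n^{-1/4}$.}
\end{example}

Finally we consider Markov matrices. Let $(\xi_{i,j})_{i,j\geq1}$ be i.i.d.\
copies of a non-negative random variable $\bx$, and put
$\rho_i=\sum_{j\leq n}\xi_{i,j}$. Let $M$ be the $n\times n$ matrix with entries
$\xi_{i,j}/\rho_i$. If $\rho_i=0$, we take the $i$-th row of $M$ to be the basis
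vector $e_i$.

\begin{theorem}[Markov matrices]\label{th:markov}\leavevmode
\begin{enumerate}[1.]
\item If $\bx$ has mean $\kappa$ and variance $\varsigma^2\in(0,\infty)$, then
almost surely $\mu_{(\kappa/\varsigma)\sqrt n\,M}\weak\cU$.
\item If $t^\alpha\,\dP(\bx\geq t)$ has a finite positive limit as $t\to\infty$,
for some $\alpha\in(0,1)$, then almost surely $\mu_M\weak\mu_\alpha$, where
$\mu_\alpha$ is the measure of \cite[Th.~1.2]{BCCP}.
\end{enumerate}
\end{theorem}

When $\bx$ has a bounded density, these are the eigenvalue theorems of
\cite{BCC} and \cite{BCCP} respectively.

\begin{remark}[The rate: a conjecture]
We conjecture that $\delta_n\to0$ alone implies the circular law, but we do not
prove this. Our argument loses powers of $\log n$, because it works on discs of
polynomially small radius and treats dyadic scales separately. In particular it
does not reach the very sparse i.i.d.\ matrices of \cite{RT,SSS}.
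\end{remark}

Section \ref{se:chains} contains the deterministic construction. Theorem
\ref{th:main} is proved in Section \ref{se:eig}, and Theorems \ref{th:circ} and
\ref{th:markov} in Section \ref{se:appl}.

\section{Approximate Jordan chains}\label{se:chains}

There is no randomness in this section. We write $\|\cdot\|$ for the Euclidean
norm and the operator norm, and $A_i$ for the $i$-th row of $A$. It is convenient
to number the singular values from below as well, by setting
$\sigma_j(A):=s_{n-j+1}(A)$.

\subsection{Regular points}

For an $n\times n$ matrix $A$, let
\[
S_j(z):=s_1(A-z)\cdots s_j(A-z),\qquad S_0(z):=1 .
\]
This is the operator norm of the $j$-th exterior power of $A-z$. It therefore
bounds every $j\times j$ minor of $A-z$, in any pair of orthonormal bases. We
call $z_0$ \emph{regular} for $A$ if
\begin{equation}\label{eq:reg}
S_j(z)\leq \e^{n^4|z-z_0|}\,S_j(z_0)
\qquad\text{for all }z\in\dC\text{ and }1\leq j\leq n .
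\end{equation}
In this case $S_j(z_0)>0$ for all $j$. The matrices $A$ and $A^\top$ have the
same regular points.

\begin{lemma}[Most points are regular]\label{le:reg}
For every $A$ and every $R>0$, the set of points of $\{|z_0|\leq R\}$ which are
not regular for $A$ has Lebesgue measure at most $2\pi R\,n^{-2}$.
\end{lemma}

\begin{proof}
The function $u_j=\log S_j$ is subharmonic on $\dC$, being the logarithm of the
norm of a matrix polynomial. Moreover $u_j(z)=j\log|z|+o(1)$ as $z\to\infty$.
Hence its Riesz measure $\tau_j$ has mass $j$. The Hadamard representation of
subharmonic functions of order zero \cite[Ch.~4]{HK} gives, whenever $z_0$ is not
an eigenvalue of $A$,
\[
u_j(z)-u_j(z_0)=\int\log\frac{|z-\zeta|}{|z_0-\zeta|}\,\tau_j(\dd\zeta)
\leq|z-z_0|\int\frac{\tau_j(\dd\zeta)}{|z_0-\zeta|}.
\]
Such a point is therefore regular if
$\sum_j\int|z_0-\zeta|^{-1}\tau_j(\dd\zeta)\leq n^4$. The integral of this sum
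over $\{|z_0|\leq R\}$ is at most $2\pi R\sum_jj\leq2\pi Rn^2$. We conclude by
Markov's inequality.
\end{proof}

\subsection{Holomorphic frames}\label{se:frames}

For the rest of the section we fix $b\geq1$, $n\geq60$, a point $z_0$ with
$|z_0|\leq n^b$, and positive integers $K,k$ with $kK\leq n$. Set
\begin{equation}\label{eq:par}
\Lambda:=n^{b+5},\qquad \eta:=\Lambda^{-35k},\qquad \ell:=\frac1{10n^4},
\qquad z_w:=z_0+\ell w\quad(w\in\dD).
\end{equation}
We study the closed set of matrices
\begin{equation}\label{eq:E}
\cE:=\big\{A:\ \|A\|\leq n^b,\ \ z_0\text{ is regular for }A,\ \
\sigma_K(A-z_0)\leq\eta\big\}.
\end{equation}
It is stable under transposition.

\begin{lemma}[Frames]\label{le:frame}
Let $A\in\cE$. There are a holomorphic map $U:\dD\to\dC^{n\times K}$ and a matrix
$Q\in\dC^{n\times K}$ with orthonormal columns such that, for all $w\in\dD$,
\begin{equation}\label{eq:frame}
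Q^*U(w)=I_K,\qquad\|U(w)\|\leq6n,\qquad\|(A-z_w)U(w)\|\leq6n\eta .
\end{equation}
\end{lemma}

\begin{proof}
Put $r=n-K$. Choose unitary matrices $O_1,O_2$ such that $O_1^*(A-z_0)O_2$ is
diagonal, with the singular values in decreasing order. Write
\[
Y(z):=O_1^*(A-z)O_2=\begin{pmatrix}Y_{11}&Y_{12}\\Y_{21}&Y_{22}\end{pmatrix},
\qquad D(z):=\det Y_{11}(z),
\]
where $Y_{11}$ has size $r\times r$. Then $D(z_0)=S_r(z_0)>0$. By \eqref{eq:reg},
on the disc $|z-z_0|\leq n^{-4}$ every $j\times j$ minor of $Y(z)$ has modulus at
most $\e\,S_j(z_0)$. The Schwarz lemma applied to $D-D(z_0)$ then gives, for
$w\in\dD$,
\[
|D(z_w)|\geq\Big(1-\frac{\e+1}{10}\Big)S_r(z_0)\geq\frac12\,S_r(z_0).
\]

By Cramer's rule, each entry of $Y_{11}^{-1}Y_{12}$ is, up to a sign, an
$r\times r$ minor of $Y$ divided by $D$. At $z_w$ its modulus is thus at most
$2\e\leq6$. Each entry of $Y_{22}-Y_{21}Y_{11}^{-1}Y_{12}$ is an
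$(r+1)\times(r+1)$ minor divided by $D$. At $z_w$ its modulus is at most
\[
2\e\,\frac{S_{r+1}(z_0)}{S_r(z_0)}=2\e\,\sigma_K(A-z_0)\leq6\eta .
\]
Let $Q$ consist of the last $K$ columns of $O_2$, and define
\[
U(w):=O_2\begin{pmatrix}-Y_{11}^{-1}(z_w)\,Y_{12}(z_w)\\ I_K\end{pmatrix}.
\]
Bounding operator norms by Hilbert--Schmidt norms gives \eqref{eq:frame}.
\end{proof}

We call $U$ a \emph{frame} of $A$. Its Taylor coefficients form approximate
Jordan chains, and are therefore linearly independent in a quantitative sense.

\begin{lemma}[Chains]\label{le:chain}
Let $U(w)=\sum_jU_jw^j$ be a frame of $A\in\cE$. Then the $n\times kK$ matrix
$\bU:=(U_0,\dots,U_{k-1})$ satisfies
\[
\|\bU c\|\geq\Lambda^{-k}\|c\|\qquad\text{for all }c\in\dC^{kK}.
\]
\end{lemma}

\begin{proof}
Put $T=(A-z_0)/\ell$, so that $\|T\|\leq20n^{b+4}\leq\Lambda$, and set $U_j=0$ for
$j<0$. Since $A-z_w=\ell(T-w)$, Cauchy's inequality and \eqref{eq:frame} give
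\[
\|TU_j-U_{j-1}\|\leq6n\eta/\ell\leq\Lambda\eta .
\]
By induction, $\|T^tU_j-U_{j-t}\|\leq t\Lambda^t\eta$ for all $t\geq0$. Moreover
$Q^*U_0=I_K$ and $Q^*U_j=0$ for $j\neq0$.

Write $c=(c_0,\dots,c_{k-1})$ with $c_j\in\dC^K$, and choose $t$ for which
$\|c_t\|$ is largest. Then
\[
\|Q^*T^t\bU c-c_t\|\leq k^2\Lambda^{k-1}\eta\,\|c_t\|\leq\tfrac12\|c_t\| .
\]
Hence $\|c\|\leq\sqrt k\,\|c_t\|\leq2\sqrt k\,\Lambda^{k-1}\|\bU c\|
\leq\Lambda^k\|\bU c\|$.
\end{proof}

\subsection{Changing one row}

For a function $f$ on $\dD$, write $|f|_{1/2}:=\max_{|w|\leq1/2}|f(w)|$. We say
that the index $i$ is \emph{active} for $A\in\cE$ if there is a holomorphic map
$y:\dD\to\dC^n$ such that
\begin{equation}\label{eq:active}
\sup_{w\in\dD}\|y(w)\|\leq6n,\qquad
\sup_{w\in\dD}\|y(w)^\top(A-z_w)\|\leq6n\eta,\qquad
|y_i|_{1/2}\geq\Lambda^{-2k}.
\end{equation}
Let $\cE_i$ be the set of $A\in\cE$ for which $i$ is active. It is closed, by
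Montel's theorem.

\begin{lemma}[Active rows]\label{le:active}
Every $A\in\cE$ has at least $kK$ active indices.
\end{lemma}

\begin{proof}
Let $V$ be a frame of $A^\top$, and let $\bV$ be the corresponding matrix from
Lemma \ref{le:chain}. At least $kK$ rows of $\bV$ have norm at least
$\Lambda^{-k}/\sqrt n$. Otherwise some unit vector $c$ would be annihilated by all
such rows, and then $\|\bV c\|<\Lambda^{-k}$.

If row $i$ is one of them, it has an entry of modulus at least $\Lambda^{-k}/n$.
This entry is a Taylor coefficient of $y_i$ of order less than $k$, where $y$ is
a column of $V$. By Cauchy's inequality,
$|y_i|_{1/2}\geq2^{-k}\Lambda^{-k}/n\geq\Lambda^{-2k}$. The other two conditions
in \eqref{eq:active} follow from \eqref{eq:frame}.
\end{proof}

We need a standard inequality for products. If $f,g$ are holomorphic on $\dD$ and
bounded by $1$, then
\begin{equation}\label{eq:prod}
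|f|_{1/2}\,|g|_{1/2}\leq\sup_{\dD}|fg|^{1/5}.
\end{equation}
Indeed, the Poisson kernel of the disc of radius $3/4$ is at least $1/5$ at points
of modulus at most $1/2$. Since $\log|f|$ is subharmonic and non-positive,
$\log|f|_{1/2}$ is at most one fifth of the mean of $\log|f|$ over the circle of
radius $3/4$. Adding the same bound for $g$ gives \eqref{eq:prod}.

\begin{proposition}[Confinement of an active row]\label{pr:conf}
For every $A'\in\cE$ and every $i$, there is an affine subspace $W\subset\dC^n$ of
codimension $kK$ with the following property. If $A\in\cE_i$ agrees with $A'$
outside row $i$, then $\dist(A_i,W)\leq\Lambda^{-k}$.
\end{proposition}

\begin{proof}
Fix a frame $U$ of $A'$, with matrix of Taylor coefficients $\bU$, and set
\[
W:=A'_i+\{v:\ v\bU=0\}.
\]
By Lemma \ref{le:chain}, $W$ has codimension $kK$.

Let $A$ be as in the statement, let $y$ satisfy \eqref{eq:active}, and put
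$v=A_i-A_i'$. For a column $x$ of $U$, define $g(w)=v\,x(w)$. Since $A$ and $A'$
differ only in row $i$,
\[
y_i(w)\,g(w)=y(w)^\top(A-z_w)\,x(w)-y(w)^\top(A'-z_w)\,x(w).
\]
By \eqref{eq:active} and \eqref{eq:frame}, each term on the right has modulus at
most $36n^2\eta$. Hence $|y_ig|\leq\Lambda^2\eta$ on $\dD$. We also have
$|y_i|\leq6n\leq\Lambda$ and $|g|\leq12n^{b+1}\leq\Lambda$. Applying
\eqref{eq:prod} to $y_i/\Lambda$ and $g/\Lambda$, we find
\[
|g|_{1/2}\leq\frac{\Lambda^2\eta^{1/5}}{|y_i|_{1/2}}\leq\Lambda^{2k+2}\eta^{1/5}.
\]
The entries of $v\bU$ are the first $k$ Taylor coefficients of the functions $g$,
as $x$ runs over the columns of $U$. Cauchy's inequality therefore gives
\[
\|v\bU\|\leq\sqrt n\,2^k\Lambda^{2k+2}\eta^{1/5}\leq\Lambda^{3k+2}\eta^{1/5}.
\]
Using Lemma \ref{le:chain} once more, and $\eta^{1/5}=\Lambda^{-7k}$,
\[
\dist(A_i,W)\leq\Lambda^k\|v\bU\|\leq\Lambda^{2-3k}\leq\Lambda^{-k}.\qedhere
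\]
\end{proof}

\section{Convergence of eigenvalues}\label{se:eig}

In this section we prove Theorem \ref{th:main}. Throughout,
$m:=\lceil n(\log n)^{-3}\rceil$. The letters $c,C$ denote positive constants
which do not depend on $n$ and may change from line to line. The main step is the
following lemma.

\begin{lemma}[Lower bounds on the singular values]\label{le:lower}
Assume (H1) and (H2). There are $c\in(0,1)$ and $C>0$ such that for almost every
$z\in\dC$, with probability tending to one,
\begin{align}
\sigma_j(X-z)&\geq n^{-Cm/j} &&\text{for }1\leq j<2m,\label{eq:low1}\\
\sigma_j(X-z)&\geq c\,(j/n)^{B+1} &&\text{for }2m\leq j\leq n.\label{eq:low2}
\end{align}
If (H3) also holds, then for almost every $z$ these bounds hold almost surely for
all large $n$.
\end{lemma}

We first deduce the theorem. Let $\varepsilon\in(0,c)$, and define $t_\varepsilon$
by $c\,t_\varepsilon^{B+1}=\varepsilon$. When \eqref{eq:low1} and \eqref{eq:low2}
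hold,
\begin{equation}\label{eq:ui}
\int_0^\varepsilon|\log s|\,\nu_{X,z}(\dd s)
\leq\frac{Cm\log n}{n}\sum_{j<2m}\frac1j
+\int_0^{t_\varepsilon}\big|\log(c\,t^{B+1})\big|\,\dd t .
\end{equation}
The first term is $O(1/\log n)$. The second does not depend on $n$ and vanishes as
$\varepsilon\to0$.

Next, the diagonal of $XX^*$ is majorized by its spectrum, and $t\mapsto t^{p/2}$
is concave. Therefore
\begin{equation}\label{eq:schatten}
\sum_js_j(X)^p\leq\sum_i\|X_i\|^p .
\end{equation}
Since $s_j(X-z)\leq s_j(X)+|z|$, assumption (H1) shows that
$\int s^p\,\nu_{X,z}(\dd s)$ is bounded in probability. Together with
\eqref{eq:ui}, this proves that for almost every $z$ the logarithm is uniformly
integrable for $(\nu_{X,z})_{n\geq1}$ in probability. Under (H3) the same holds
almost surely.

We now use Girko's Hermitization in the form of \cite[Lem.~4.3]{BC}. It states
that if, for almost every $z$, $\nu_{X,z}\weak\nu_z$ and the logarithm is
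uniformly integrable for $(\nu_{X,z})$, then $\mu_X$ converges to a probability
measure $\mu$ satisfying \eqref{eq:pot}. The lemma is valid both in probability
and almost surely. This gives the first part of Theorem \ref{th:main}.

For the second part, recall that by interlacing, changing one row of $X$ changes
the distribution function of $\nu_{X,z}$ by at most $1/n$. By the bounded
differences inequality and the Borel--Cantelli lemma, the convergence
$\nu_{X,z}\weak\nu_z$ then holds almost surely. Theorem \ref{th:main} follows, and
it remains to prove Lemma \ref{le:lower}.

\subsection{Extreme singular values}

For $1\leq d\leq n$ and $t>0$, define
\[
\pi(d,t):=\max_i\ \sup_{\codim W\geq d}\ \dP\big(\dist(X_i,W)\leq t\big),
\]
where the supremum is over affine subspaces.

\begin{theorem}\label{th:extreme}
Let $X$ have independent rows, and let $b,n,z_0,K,k,\Lambda$ be as in Section
\ref{se:frames}. Then
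\[
\dP\Big(\|X\|\leq n^b,\ z_0\text{ is regular for }X,\
\sigma_K(X-z_0)\leq\Lambda^{-35k}\Big)\leq\frac n{kK}\,\pi(kK,\Lambda^{-k}).
\]
\end{theorem}

\begin{proof}
The event in question is $\{X\in\cE\}$. By Lemma \ref{le:active},
\[
\dP(X\in\cE)\leq\frac1{kK}\sum_{i=1}^n\dP(X\in\cE_i).
\]
Fix $i$ and fix the values of all rows other than $X_i$. Let $\Sigma$ be the set
of vectors which, placed in row $i$, complete these rows to a matrix of $\cE_i$.
If $\Sigma$ is not empty, choose one such matrix $A'$. By Proposition
\ref{pr:conf}, all of $\Sigma$ lies within distance $\Lambda^{-k}$ of a single
affine subspace of codimension $kK$. Hence
$\dP(X_i\in\Sigma)\leq\pi(kK,\Lambda^{-k})$. By independence and Fubini's theorem,
the same bound holds for $\dP(X\in\cE_i)$.
\end{proof}

We now prove \eqref{eq:low1}. Choose $b\geq2/p$, and under (H3) take $b$ at least
as large as the exponent appearing there. By \eqref{eq:schatten} and (H1),
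$\|X\|\leq n^b$ with probability tending to one. Under (H3) this holds almost
surely for all large $n$. By Lemma \ref{le:reg} and Fubini's theorem, for every
$R>0$,
\[
\int_{|z|\leq R}\ \sum_n\dP(z\text{ is not regular for }X)\,\dd z<\infty .
\]
Thus for almost every $z$, almost surely, $z$ is regular for $X$ for all large
$n$. Fix such a $z$.

For each power of two $K<2m$, apply Theorem \ref{th:extreme} with $z_0=z$ and
$k=\lceil m/K\rceil$. For large $n$ we have $m\leq kK\leq3m\leq n$, and there are
at most $2\log n$ values of $K$. The union of the corresponding events has
probability at most
\begin{equation}\label{eq:union}
2(\log n)\,\frac nm\,\pi(m,n^{-b}).
\end{equation}
For large $n$ we also have $n^{-b}\leq(m/n)^B$, so (H2) gives
$\pi(m,n^{-b})\leq B(m/n)^2$. Hence \eqref{eq:union} is $O((\log n)^{-2})$. Under
(H3) it is $O(n^{-2}(\log n)^4)$, which is summable.

Suppose that $\|X\|\leq n^b$, that $z$ is regular, and that none of these events
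occurs. Given $j<2m$, take the power of two $K$ with $K\leq j<2K$. Then
$k\leq3m/K\leq6m/j$, and
\[
\sigma_j(X-z)\geq\sigma_K(X-z)\geq\Lambda^{-210m/j}.
\]
This is \eqref{eq:low1}.

\subsection{Moderately small singular values}

It remains to prove \eqref{eq:low2}, which we do for every $z$. The argument is a
regularized form of the negative second moment argument of Tao and Vu
\cite{TaoVu}, used in \cite[Sec.~4.2]{BCCP}.

\begin{lemma}[Counting small singular values]\label{le:count}
For all $z\in\dC$, $1\leq K\leq n$ and $\theta,t>0$,
\[
\dP\big(\sigma_K(X-z)\leq\theta\big)\leq
\frac{2n}K\Big(\pi(K,t)+\frac{2\theta^2}{t^2}\Big).
\]
\end{lemma}

\begin{proof}
Let $Y=X-z$ and $H_i=\sum_{j\neq i}Y_j^*Y_j$, and let $\Pi_i$ be the spectral
projection of $H_i$ on $[0,\theta^2]$. By the Schur complement formula,
\[
\theta^2\big[(\theta^2+YY^*)^{-1}\big]_{i,i}
=\frac1{1+Y_i(\theta^2+H_i)^{-1}Y_i^*}
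\leq\frac1{1+\|Y_i\Pi_i\|^2/(2\theta^2)} .
\]
If $\sigma_K(Y)\leq\theta$, then the left sides sum over $i$ to at least $K/2$. In
that case we also have $\rank\Pi_i\geq K$ for every $i$, because $H_i\leq Y^*Y$.
Therefore
\[
\frac K2\,\ind_{\{\sigma_K(Y)\leq\theta\}}\leq\sum_{i=1}^n
\ind_{\{\rank\Pi_i\geq K\}}
\Big(\ind_{\{\|Y_i\Pi_i\|\leq t\}}+\frac{2\theta^2}{t^2}\Big).
\]
Now $\|Y_i\Pi_i\|$ is the distance from $X_i$ to the affine subspace
$ze_i+\{v:v\Pi_i=0\}$. This subspace has codimension $\rank\Pi_i$ and is
independent of $X_i$. Taking expectations proves the lemma.
\end{proof}

Let $m\leq K\leq n/(12B)$ and $a=K/n$. Denote by $\mathcal N_K$ the number of
singular values of $X-z$ in $[0,a^{B+1}]$. Lemma \ref{le:count} with $t=a^B$ and
$\theta=a^{B+1}$, together with (H2), gives
\[
\dP(\mathcal N_K\geq K)\leq2(B+2)a\leq\tfrac12 .
\]
Changing one row changes $\mathcal N_K$ by at most one. The bounded differences
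inequality then gives first $\dE\,\mathcal N_K\leq K+\sqrt n$, and next, for large
$n$,
\[
\dP(\mathcal N_K\geq2K)\leq\e^{-K^2/(2n)}\leq\e^{-m^2/(2n)} .
\]
These probabilities are summable over $K$ and $n$. Hence almost surely, for all
large $n$, we have $\sigma_{2K}(X-z)\geq(K/n)^{B+1}$ for every $K$ in the above
range. Given $j\geq2m$, we take
$K=\min(\lfloor j/2\rfloor,\lfloor n/(12B)\rfloor)$ and obtain \eqref{eq:low2}.
This completes the proof of Lemma \ref{le:lower}.

\section{Circular law and Markov matrices}\label{se:appl}

To verify (H2), it is enough to find constants $c,C,\gamma>0$ such that
\begin{equation}\label{eq:H2bis}
\dP\big(\dist(X_i,W)<c\,a^\gamma\big)\leq Ca^2
\end{equation}
for the same range of $n,i,a,W$. Indeed, we may then enlarge $B$, since (H2) is
trivial for $a\geq B^{-1/2}$. We shall also use that the linear span $\overline W$
of such an affine subspace $W$ has codimension at least $an-1\geq an/2$.

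\subsection{Proof of Theorem \ref{th:circ}}

Suppose that $\delta_n=O((\log n)^{-9})$, so that $\delta_n\leq Ca^3$ in the range
of (H2). Let $\Pi$ be the projection onto the orthogonal complement of
$\overline W$. Then $\dist(X_i,W)\geq\|X_i\Pi\|$ and $\rank\Pi\geq an/2$. By
Markov's inequality,
\[
\dP\big(\dist(X_i,W)^2\leq a/4\big)\leq4\delta_n/a\leq Ca^2 .
\]
Thus (H2) holds, and it suffices to prove the last assertion of the theorem.

Assume then that $\delta_n\to0$ and that (H2) holds. Taking $\Pi=I$ in
\eqref{eq:delta} gives $\dE\|X_i\|^2\leq1+\delta_n$. Hence $N+X$ satisfies (H1)
with $p=2$, as well as (H2). The same is true of $N+G$, since the quantity
\eqref{eq:delta} for $G$ is at most $n^{-1/2}$. We take $G$ independent of $X$,
and set $\delta_n'=\delta_n+2n^{-1/2}$.

For $z\in\dC$ and $\theta\in(0,1)$, define
\[
L_\theta(A):=\frac1n\log\det\big(\theta^2+(A-z)^*(A-z)\big).
\]
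We compare $L_\theta(N+X)$ with $L_\theta(N+G)$ by Lindeberg's method, replacing
the rows of $X$ by those of $G$ one at a time. At step $i$, the $i$-th row of the
shifted matrix is $x+u_i$, where $u_i=N_i-ze_i$ and $x$ is either $X_i$ or $G_i$.
Let $H$ be the sum of $v^*v$ over the other rows $v$ of the shifted matrix, and
let $R=(\theta^2+H)^{-1}$. Then $R$ is independent of $x$, and the logarithm of
the determinant equals
\[
\log\det(\theta^2+H)+\log\big(1+(x+u_i)R(x+u_i)^*\big).
\]
We have $R=\int_0^{\theta^{-2}}\ind_{(t,\infty)}(R)\,\dd t$, and the integrand is
an orthogonal projection. So \eqref{eq:delta} gives
\[
\dE\big|xRx^*-n^{-1}\tr R\big|\leq\theta^{-2}\delta_n' .
\]
Applying \eqref{eq:delta} to a projection of rank one gives
\[
\dE|xRu_i^*|\leq\theta^{-2}\|u_i\|\sqrt{\delta_n'} .
\]
The function $t\mapsto\log(1+t)$ is $1$-Lipschitz on $[0,\infty)$. For both
choices of $x$, we may therefore compare $\log(1+(x+u_i)R(x+u_i)^*)$ with the same
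quantity $\log(1+n^{-1}\tr R+u_iRu_i^*)$. Summing over $i$, we obtain
\begin{equation}\label{eq:lind}
\dE\big|L_\theta(N+X)-L_\theta(N+G)\big|
\leq\frac4{\theta^2}\Big(\delta_n'+\sqrt{\delta'_n}\ \frac1n\sum_i\|u_i\|\Big)
\longrightarrow0 .
\end{equation}

For any matrix $A$ and any $\varepsilon\leq1/2$,
\[
0\leq L_\theta(A)-\frac2n\log|\det(A-z)|
\leq\frac{\theta^2}{\varepsilon^2}+3\int_0^\varepsilon|\log s|\,\nu_{A,z}(\dd s).
\]
By Lemma \ref{le:lower}, the bound \eqref{eq:ui} applies to $N+X$ and to $N+G$. We
let $n\to\infty$, then $\theta\to0$, then $\varepsilon\to0$. With \eqref{eq:lind},
this shows that for almost every $z$,
\[
\frac1n\log|\det(N+X-z)|-\frac1n\log|\det(N+G-z)|\longrightarrow0
\quad\text{in probability.}
\]
The squared Hilbert--Schmidt norms of both matrices are $O(n)$ in probability.
These two facts are the hypotheses of the replacement principle
\cite[Th.~2.1]{TaoVu}, whose conclusion is the asserted comparison of
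$\mu_{N+X}$ with $\mu_{N+G}$. For $N=0$ it is classical that $\mu_G\weak\cU$; see
\cite{BC}. This proves Theorem \ref{th:circ}.

\subsection{Distance to a subspace}

The next lemma is a variant of the distance estimates of \cite{TaoVu,BCCP} which
requires neither moments nor a density.

\begin{lemma}[Independent coordinates]\label{le:dist}
Let $\xi\in\dC^n$ have i.i.d.\ coordinates, let $\beta>0$, and set
$q=\dP(|\xi_1-\xi_2|\geq\beta)$. For every linear subspace $W$ of codimension $d$,
\[
\dP\Big(\dist(\xi,W)\leq\tfrac1{30}\,\beta d\sqrt{q/n}\Big)\leq C\e^{-cqd},
\]
where $c,C>0$ are absolute constants.
\end{lemma}

\begin{proof}
We may assume $qd\geq8$. In this proof vectors are columns. Let $\xi'$ be an
independent copy of $\xi$, and let $\epsilon$ be an independent vector of i.i.d.\
uniform signs. Then $\xi$ has the law of $\frac12(\xi+\xi')+\Delta\epsilon$, where
$\Delta$ is diagonal with entries $\frac12(\xi_j-\xi_j')$. Let $\Pi$ be the
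projection onto $W^\perp$, and let $P_J$ be the coordinate projection onto
$J=\{j:|\xi_j-\xi'_j|\geq\beta\}$.

By Chernoff's bound, outside an event of probability $2\e^{-qd/8}$,
\[
\tr(P_J\Pi P_J)=\sum_{j\in J}\Pi_{j,j}\geq qd/2,\qquad|J|\leq2qn .
\]
The eigenvalues of $P_J\Pi P_J$ lie in $[0,1]$, and those below $d/(8n)$ sum to at
most $qd/4$. So at least $r=\lceil qd/4\rceil$ of them are at least $d/(8n)$.
Hence $\Pi\Delta P_J$ has $r$ singular values which are at least
$\gamma_0:=\frac\beta2\sqrt{d/(8n)}$.

Condition on $\xi$, $\xi'$ and the signs outside $J$. The distance to $W$ then has
the form $\|v+\Pi\Delta P_J\epsilon\|$ with $v$ fixed. Let $P$ be the projection
onto the span of the top $r$ right singular vectors of $\Pi\Delta P_J$. The
distance is at least $\gamma_0\|P(\epsilon+v')\|$ for some fixed vector $v'$. It
is thus at least $\gamma_0\|P'\epsilon\|$, where $P'\leq P$ is a projection of
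rank $r-1$ with $P'v'=0$. By the Hanson--Wright inequality \cite{RVHW},
\[
\|P'\epsilon\|^2\geq(r-1)/2\geq qd/16
\]
outside an event of probability $C\e^{-cqd}$. Since
$\gamma_0\sqrt{qd/16}>\frac1{30}\beta d\sqrt{q/n}$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{th:markov}}

Put $X=t_nM$, where $t_n=(\kappa/\varsigma)\sqrt n$ in part 1 and $t_n=1$ in part
2. Write $\xi_i=(\xi_{i,1},\dots,\xi_{i,n})$. The event $\rho_i=0$ has
exponentially small probability. Outside it, for every affine subspace $W$,
\begin{equation}\label{eq:span}
\dist(X_i,W)\geq\frac{t_n}{\rho_i}\,\dist(\xi_i,\overline W).
\end{equation}

We begin with the distance bound in (H3), in both cases. Since $\bx$ is not
constant, we can fix $\beta>0$ for which $q>0$ in Lemma \ref{le:dist}. If
$\codim W\geq an$ and $a\geq(\log n)^{-3}$, the lemma gives
\begin{equation}\label{eq:fixed}
\dP\big(\dist(\xi_i,\overline W)\leq c\,a\sqrt n\big)\leq C\e^{-can}.
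\end{equation}
Moreover $\bx$ has a finite moment of some positive order, so
$\dP(\rho_i>n^{b})\leq n^{-3}$ when $b$ and $n$ are large. Together with
\eqref{eq:span} and \eqref{eq:fixed}, this proves the distance bound in (H3).

\smallskip
\emph{Part 1.} By Markov's inequality, $\dP(\rho_i>\kappa n/a^2)\leq a^2$. Thus
\eqref{eq:span} and \eqref{eq:fixed} give \eqref{eq:H2bis} with $\gamma=3$.

Since $\bx\geq0$, the probability that $\rho_i<\kappa n/2$ is exponentially small.
So almost surely, for all large $n$ and all $i\leq n$,
\[
\|X_i\|^2\leq\frac{4\|\xi_i\|^2}{\varsigma^2n}.
\]
By the strong law of large numbers, the sequence in (H1) with $p=2$ is almost
surely bounded.

It remains to identify the singular values. Let $Z$ be the matrix with entries
$(\xi_{i,j}-\kappa)/(\varsigma\sqrt n)$. When all $\rho_i$ are positive, $X$
differs by a matrix of rank one from
$\operatorname{diag}(\kappa n/\rho_i)\,Z$. Fix $\varepsilon>0$. With probability
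tending to one, $|\kappa n/\rho_i-1|\leq\varepsilon$ for all but $o(n)$ indices
$i$. Hence $X-Z$ is the sum of a matrix of rank $o(n)$ and a matrix of squared
Hilbert--Schmidt norm $O(\varepsilon^2n)$. By interlacing and the
Hoffman--Wielandt inequality, $\nu_{X,z}$ has the same limit in probability as
$\nu_{Z,z}$. For i.i.d.\ centered entries of variance $1/n$, this limit exists and
satisfies \eqref{eq:pot} with $\mu=\cU$; see \cite[Sec.~4]{BC}. Theorem
\ref{th:main} now gives part 1.

\smallskip
\emph{Part 2.} Here $\|X_i\|\leq1$, so the sequence in (H1) is bounded. For (H2)
we apply Lemma \ref{le:dist} with $\beta=(a^3n)^{1/\alpha}$, which tends to
infinity uniformly in $a\geq(\log n)^{-3}$. The tail assumption gives
\[
q\geq\dP(\bx\geq2\beta)\,\dP(\bx\leq\beta)\geq\frac c{a^3n}.
\]
Therefore $\dist(\xi_i,\overline W)\geq c\beta$ outside an event of probability
$C\e^{-c/a^2}\leq Ca^2$. Furthermore, for $t>0$,
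\[
\dP(\rho_i>t)\leq n\,\dP(\bx>t)+\frac nt\,\dE\big[\bx\ind_{\{\bx\leq t\}}\big]
\leq Cnt^{-\alpha}.
\]
Taking $t=(n/a^2)^{1/\alpha}$ and using \eqref{eq:span}, we obtain
\eqref{eq:H2bis} with $\gamma=5/\alpha$.

Finally, \cite[Th.~1.1]{BCCP} states that, under the tail assumption alone,
$\nu_{M,z}\weak\nu_{\alpha,z}$ almost surely for every $z$, where $\nu_{\alpha,z}$
depends only on $\alpha$ and $|z|$. Theorem \ref{th:main} then shows that $\mu_M$
converges almost surely to the measure given by \eqref{eq:pot} with
$\nu_z=\nu_{\alpha,z}$. This is the relation that defines $\mu_\alpha$ in
\cite{BCCP}, and the proof is complete.

\begin{thebibliography}{99}

\bibitem{Adamczak} R.~Adamczak, Some remarks on the Dozier--Silverstein theorem
for random matrices with dependent entries, \emph{Random Matrices Theory Appl.}
2 (2013), 1250017.

\bibitem{ABI} N.~Alon, L.~Babai and A.~Itai, A fast and simple randomized parallel
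algorithm for the maximal independent set problem, \emph{J. Algorithms} 7 (1986),
567--583.

\bibitem{BaiZhou} Z.~Bai and W.~Zhou, Large sample covariance matrices without
independence structures in columns, \emph{Statist. Sinica} 18 (2008), 425--442.

\bibitem{BCC} C.~Bordenave, P.~Caputo and D.~Chafa\"\i, Circular law theorem for
random Markov matrices, \emph{Probab. Theory Related Fields} 152 (2012), 751--779.

\bibitem{BCCP} C.~Bordenave, P.~Caputo, D.~Chafa\"\i\ and D.~Piras, Spectrum of
large random Markov chains: heavy-tailed weights on the oriented complete graph,
\emph{Random Matrices Theory Appl.} 6 (2017), 1750006.

\bibitem{BC} C.~Bordenave and D.~Chafa\"\i, Around the circular law,
\emph{Probab. Surv.} 9 (2012), 1--89.

\bibitem{HanSong} Y.~Han and Z.~Song, A new second-moment method for spectral
measures of inhomogeneous non-Hermitian random matrices, arXiv:2611.25547.

\bibitem{HK} W.~K.~Hayman and P.~B.~Kennedy, \emph{Subharmonic functions, Vol.~I},
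Academic Press, 1976.

\bibitem{HL} J.~Heiny and M.~Louvaris, Spectrum of non-Hermitian self-normalized
random matrices with heavy tails, arXiv:2611.17064.

\bibitem{NguyenVu} H.~H.~Nguyen and V.~Vu, Circular law for random discrete
matrices of given row sum, \emph{J. Comb.} 4 (2013), 1--30.

\bibitem{PajorPastur} A.~Pajor and L.~Pastur, On the limiting empirical measure of
eigenvalues of the sum of rank one matrices with log-concave distribution,
\emph{Studia Math.} 195 (2009), 11--29.

\bibitem{RT} M.~Rudelson and K.~Tikhomirov, The sparse circular law under minimal
assumptions, \emph{Geom. Funct. Anal.} 29 (2019), 561--637.

\bibitem{RV} M.~Rudelson and R.~Vershynin, The Littlewood--Offord problem and
invertibility of random matrices, \emph{Adv. Math.} 218 (2008), 600--633.

\bibitem{RVHW} M.~Rudelson and R.~Vershynin, Hanson--Wright inequality and
sub-gaussian concentration, \emph{Electron. Commun. Probab.} 18 (2013), no.~82.

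\bibitem{SSS} A.~Sah, J.~Sahasrabudhe and M.~Sawhney, The sparse circular law,
revisited, \emph{Bull. Lond. Math. Soc.} 57 (2025).

\bibitem{SZ} J.~Sj\"ostrand and M.~Zworski, Elementary linear algebra for advanced
spectral problems, \emph{Ann. Inst. Fourier} 57 (2007), 2095--2141.

\bibitem{TaoVu} T.~Tao and V.~Vu, Random matrices: universality of ESDs and the
circular law, with an appendix by M.~Krishnapur, \emph{Ann. Probab.} 38 (2010),
2023--2065.

\bibitem{XiaXiong} J.~Xia and M.~Xiong, On a question of Babadi and Tarokh,
\emph{IEEE Trans. Inform. Theory} 60 (2014), 7355--7367.

\bibitem{Yaskov} P.~Yaskov, Necessary and sufficient conditions for the
Marchenko--Pastur theorem, \emph{Electron. Commun. Probab.} 21 (2016), no.~73.

\end{thebibliography}

\end{document}
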